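\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[british]{babel}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Finsler metrics on exotic spheres all of whose geodesics are closed}
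\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1.2cm}
\begin{abstract}
We construct, on infinitely many exotic spheres, Finsler metrics all of whose geodesics are closed. The same spheres carry Finsler metrics with only finitely many closed geodesics. Thus neither property forces a simply connected manifold to be diffeomorphic to a compact rank one symmetric space.

Both results follow from a conjugacy theorem: on these spheres, the geodesic flow of every Katok metric with sufficiently small non-zero wind is realised by a smooth, strongly convex Finsler metric. The metrics are irreversible, and examples occur in all dimensions $1200t-42$ with $t\geq2$.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we ask whether the simplest geodesic dynamics determine the smooth structure of the underlying manifold. If a closed simply connected manifold has a Riemannian metric all of whose geodesics are closed, then it has the integral cohomology ring of a compact rank one symmetric space (CROSS), by the Bott--Samelson theorem \cite{Bott,Samelson}. Frauenfelder, Labrousse and Schlenk extended this to a class of flows which includes all Finsler geodesic flows \cite{FLS}. Whether the manifold must be \emph{diffeomorphic} to a CROSS, and in particular whether it can be an exotic sphere, is a long-standing problem, cf.\ \cite{Besse}. The closest constructions, due to Weinstein \cite[Appendix C]{Besse} and B\'erard-Bergery \cite{BB}, control only the geodesics issuing from one point.

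A parallel question concerns metrics with very few closed geodesics. Katok discovered Finsler metrics on the standard spheres with only finitely many, and such metrics exist on every CROSS \cite{Katok,Ziller}. It was recently proved that, for simply connected manifolds, this property also forces the integral cohomology of a CROSS \cite[Theorem 1.1]{Growth}. The corresponding statement up to diffeomorphism is left open there; it would imply that every Finsler metric on an exotic sphere has infinitely many closed geodesics.

We answer both questions in the negative for Finsler metrics. We find exotic spheres $\Sigma^n$, in infinitely many dimensions, which carry a Finsler metric all of whose geodesics are closed, and another with exactly $n$ prime closed geodesics (Theorem \ref{thm:examples}). We know of no earlier simply connected example of either kind which is not diffeomorphic to a CROSS. Like Katok's, our metrics are irreversible, and we make no claim about the Riemannian problem. The paper is arranged as follows.

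Section \ref{sec:prelim} recalls the Katok metrics and introduces \emph{lenses}, which are non-trapping compact modifications of Euclidean space. In Section \ref{sec:lenses} we attach to a homotopy sphere $\theta$ two lenses, representing $\theta$ and $-\theta$. The composite of their scattering maps is governed by a bi-additive pairing on the group $\Theta_n$ of homotopy spheres. When this pairing is trivial on $(\theta,\theta)$, we arrange for the composite to be symplectically isotopic to the identity, with support away from two opposite directions.

The main argument is in Section \ref{sec:conjugacy}. For a Katok metric with small wind, the geodesics from a point refocus at a long sequence of distinct points. We put the two lenses at the first two foci, and undo their effect in many small steps at the later ones. Smallness of these steps is what keeps the metric convex. In even dimensions consecutive foci have opposite orientations, so the resulting manifold represents $\pm2\theta$, while the geodesic flow is unchanged up to conjugacy (Theorem \ref{thm:main}).

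Finally, in Section \ref{sec:examples} we use elements of the stable stems constructed by Oka to show that $2\theta$ can be exotic, and we read off the closed geodesics.

\section{Preliminaries on Finsler geodesic flows}\label{sec:prelim}

Throughout, $n=m+1\geq7$ and all objects are smooth. An isotopy of compactly supported maps is always supported in a fixed compact set, and $\pi_0$ refers to such isotopies. We write $D_R\subset\R^n$ for the open ball of radius $R$, and $[f,g]=fgf^{-1}g^{-1}$.

\subsection{Cosphere bundles and conjugacy}

We describe a Finsler metric on $M$ by its dual norm $H:T^*M\setminus0\to(0,\infty)$, which we call a \emph{Finsler Hamiltonian}. Thus $H$ is positively homogeneous of degree one and $H^2$ has positive definite fibrewise Hessian. Equivalently, each fibre of the cosphere bundle $S_H=\{H=1\}$ is a compact hypersurface which encloses the origin and has positive definite second fundamental form. This condition is $C^2$-open. It is also preserved by convex combinations of Hamiltonians whose coefficients are functions on $M$.

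The geodesic flow is the Reeb flow of $\lambda=p\cdot dx$ on $S_H$. Two geodesic flows are \emph{strictly conjugate} if there is a diffeomorphism of the cosphere bundles preserving $\lambda$; such a map intertwines the flows, with their time parameters. By an \emph{equivalence} we mean a diffeomorphism which preserves $d\lambda$ and the orientation of its kernel. The next lemma allows us to disregard travel times.

\begin{lemma}\label{lem:moser}
If the cosphere bundles of two Finsler homotopy $n$-spheres are equivalent, then the geodesic flows are strictly conjugate.
\end{lemma}
\begin{proof}
The cosphere bundles are simply connected, so the equivalence gives two contact forms $\alpha$ and $\alpha+df$ on one closed manifold. Both are positive on the oriented kernel of $d\alpha$. Hence $\alpha_s=\alpha+s\,df$ is a contact form for $s\in[0,1]$. If $R_s$ is its Reeb field, the flow $\phi_s$ of $-fR_s$ satisfies $\frac{d}{ds}\phi_s^*\alpha_s=\phi_s^*(df-df)=0$.
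\end{proof}

Let $W\subset S_H$ be an embedded hypersurface transverse to the flow $\Phi^t$, and let $\sigma$ be a compactly supported symplectomorphism of $(W,d\lambda)$. We \emph{cut $S_H$ by $\sigma$ along $W$} by declaring that an orbit arriving at $w\in W$ continues from $\sigma(w)$. Precisely, take a flow collar $W'\times(-\epsilon,\epsilon)$ of a relatively compact neighbourhood $W'\subset W$ of $\supp\sigma$. Remove $\supp\sigma$ from $S_H$ and attach a new copy of the collar, by the identity at negative times and by $\sigma\times\id$ at positive times. The form $d\lambda$ and its oriented kernel descend to the resulting closed manifold, so equivalences still make sense. The construction depends only on the germ of $W$ along $\supp\sigma$, and it can be performed along several disjoint hypersurfaces at once.

\begin{lemma}\label{lem:slide}
Suppose that the flow embeds $W\times[0,t_1]$ in $S_H$, and identify $\Phi^{t_1}(W)$ with $W$. Cutting by $\sigma_0$ along $W$ and by $\sigma_1$ along $\Phi^{t_1}(W)$ is equivalent to cutting by $\sigma_1\sigma_0$ along $\Phi^{t_1}(W)$ alone. This remains true in the presence of other cuts whose supports miss the box $W\times[0,t_1]$.
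\end{lemma}
\begin{proof}
Take $\sigma_0^{-1}\times\id$ on $W\times(0,t_1)$ and the identity outside the box. This extends smoothly across both hypersurfaces in the collar charts.
\end{proof}

\subsection{The Katok metrics}\label{sec:katok}

Let $A\in\mathfrak{so}(n+1)$ have operator norm $\delta=\|A\|<1$. The \emph{Katok metric with wind $A$} on the unit sphere $S^n\subset\R^{n+1}$ is given by
\[
H_A(x,p)=|p|+\langle p,Ax\rangle,
\]
cf.\ \cite{Katok,Ziller}. The two summands Poisson commute. In terms of $z=x-ip/|p|$, the geodesic flow is therefore
\begin{equation}\label{eq:katok}
\Phi^t(z)=e^{it}e^{tA}z\quad\text{on}\quad S_{H_A}\cong\{z\in\C^{n+1}:\ z\cdot z=0,\ |z|^2=2\}.
\end{equation}
In particular, $\Phi^\pi$ is the cotangent lift of
\[
T=-e^{\pi A}.
\]
This is an isometry of the Katok metric, and it reverses the orientation of $S^n$ when $n$ is even. If $\delta>0$, choose orthonormal vectors $o,e$ with $Ao=\delta e$ and $Ae=-\delta o$.

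\begin{lemma}\label{lem:loops}
Suppose that an orbit starts over $o$ and is again over $o$ at a time $s\in(0,\pi/\delta)$. Then $s>\pi$, and its initial and final covectors have direction $\pm e$.
\end{lemma}
\begin{proof}
If $\xi$ is the initial direction, then \eqref{eq:katok} gives
\[
o\cos s+\xi\sin s=e^{-sA}o=o\cos\delta s-e\sin\delta s.
\]
Since $\sin\delta s\neq0$, we get $\xi=\pm e$ and $(1\pm\delta)s\in2\pi\Z$. Hence $s\geq2\pi/(1+\delta)>\pi$. The point and the covector both remain in the plane spanned by $o$ and $e$, which determines the final direction.
\end{proof}

\subsection{Lenses and scattering maps}\label{sec:scattering}

The space of oriented lines in $\R^n$ is
\[
\cL=\{(\xi,y):\ |\xi|=1,\ y\perp\xi\}\cong T^*S^m,
\]
with the symplectic form $\omega$ induced by $d\lambda$. We call $\xi$ the \emph{direction} of the line and set $\cL_R=\{|y|<R\}$.

Since $\cL$ is simply connected and $\cL\setminus\overline{\cL}_R$ is connected, every symplectic isotopy supported in $\overline{\cL}_R$ is generated by a Hamiltonian supported there. Moreover, a symplectomorphism supported in $\overline{\cL}_R$ and $C^\infty$-close to the identity is the time-one map of a $C^\infty$-small Hamiltonian of this kind. Indeed, its graph is a small closed $1$-form in a Weinstein neighbourhood of the diagonal, and scaling that form gives the isotopy.

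\begin{definition}
A \emph{lens of radius $R$} is a Finsler manifold $(B,H)$ with the following properties. The oriented manifold $B$ is obtained from $\R^n$ by replacing $\overline{D}_{R-1}$ with a compact manifold, $H=|p|$ on $\{|x|\geq R-1\}$, and every geodesic tends to infinity in both time directions. We denote by $\widehat{B}$ the closed manifold obtained by the same replacement in $S^n=\R^n\cup\{\infty\}$.
\end{definition}

The radius can always be increased. Each geodesic of a lens has an incoming and an outgoing line, and the \emph{scattering map} $\sigma:\cL\to\cL$ sends the former to the latter. It is the holonomy of the flow between transverse hypersurfaces, so it is a symplectomorphism with compact support in $\cL_R$. It varies smoothly in smooth families of lenses of fixed radius.

\section{Exotic lenses: construction and cancellation}\label{sec:lenses}

In this section we build two lenses whose scattering maps cancel up to isotopy. We write points of $\R^n$ as $(x,t)\in\R^m\times\R$, let $e=\partial_t$, and put
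\[
F_\pm=\{\xi=\pm e\}\subset\cL.
\]
These are Lagrangian copies of $\R^m$. Let $\cG$ be the group of compactly supported symplectomorphisms of $\cL$ which preserve each of $F_+$ and $F_-$.

A line with $\langle\xi,e\rangle>0$ is determined by its intersection $x$ with $\{t=0\}$ and by the horizontal part $p$ of $\xi$. This gives a symplectic chart
\begin{equation}\label{eq:chart}
\{\langle\xi,e\rangle>0\}\cong\{(x,p)\in T^*\R^m:\ |p|<1\},
\end{equation}
in which $F_+$ is the zero section. The slope of the line $(x,p)$ is $v(p)=p/\sqrt{1-|p|^2}$.

We use two consequences of the $h$-cobordism theorem and of Cerf's pseudoisotopy theorem \cite{Cerf}, valid for $m\geq6$. First, cutting $\R^n\cup\{\infty\}$ along $\{t=0\}$ and regluing gives an isomorphism $\pi_0\Diff_c(\R^m)\cong\Theta_n$. Second, every class in $\pi_0\Diff_c(\R^m)$ has a representative which is supported in a cube and preserves the last coordinate of $\R^m$.

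\subsection{A commutator pairing on homotopy spheres}

Let $\cH$ be the group of compactly supported symplectomorphisms of $T^*\R^m$ which preserve the zero section. We use coordinates $(x,P)$ on $T^*\R^m$ and consider the shear $S(x,P)=(x-P,P)$. For $\varphi\in\Diff_c(\R^m)$, let $\hat\varphi$ be its cotangent lift and let $\check\varphi=S\hat\varphi S^{-1}$.

\begin{lemma}\label{lem:pairing}
The commutator $[\hat\varphi,\check\psi]$ belongs to $\cH$, and its class defines a map
\[
c:\Theta_n\times\Theta_n\to\pi_0\cH
\]
which is a homomorphism in each variable. In particular, if $\theta=d\theta_0$ for an integer $d$ with $d^2\theta_0=0$, then $c(\theta,\theta)=1$.
\end{lemma}
\begin{proof}
Both $\hat\varphi$ and $\check\psi$ preserve the zero section. They are supported in $\{x\in\supp\varphi\}$ and $\{x+P\in\supp\psi\}$ respectively, and the intersection $K$ of these sets is compact. The commutator is the identity outside $K\cup\hat\varphi(K)\cup\check\psi(K)$. The same holds along isotopies of $\varphi$ and $\psi$, so $c$ is well defined.

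Conjugation by $\hat\varphi$ or by $\check\varphi$ acts trivially on $\pi_0\cH$. Indeed, conjugating $\varphi$ by a path of translations moves the support of either lift off any given compact set. Additivity now follows from
\[
[f_1f_2,g]=f_1[f_2,g]f_1^{-1}\,[f_1,g]\quad\text{and}\quad[f,g_1g_2]=[f,g_1]\,g_1[f,g_2]g_1^{-1},
\]
since $\Theta_n$ is abelian. Finally, $c(d\theta_0,d\theta_0)=c(\theta_0,\theta_0)^{d^2}=c(d^2\theta_0,\theta_0)$.
\end{proof}

\begin{remark}
Obtaining a compactly supported map as the commutator of two maps with transverse supports is the idea behind the Milnor--Munkres pairing. Symplectic versions appear in \cite{CKS}, and commutators of Dehn twists with cotangent lifts of exotic diffeomorphisms are studied in \cite{DRE}.
\end{remark}

\subsection{A mirror pair of lenses}

Fix $\theta\in\Theta_n$. Non-trapping will come from convex functions, so we start with the following path of metrics.

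\begin{lemma}\label{lem:path}
There are a representative $\varphi\in\Diff_c(\R^m)$ of $\theta$ and a smooth path of Riemannian metrics $g_s$ on $\R^m$, $s\in[0,1]$, Euclidean outside a fixed compact set, such that $g_0$ is Euclidean, $g_1=\varphi^*g_0$, and $|x|^2/2$ has positive definite Hessian for every $g_s$.
\end{lemma}
\begin{proof}
Let $r=|x|$. Embed the cube of Cerf's representative in the annulus $1<r<2$, preserving orientation, so that its last coordinate becomes a function of $r$. We obtain a representative $\varphi$ which is supported in this annulus and preserves $r$.

Let $\gamma_0$ be Euclidean, $\gamma_1=\varphi^*\gamma_0$, and $\gamma_s^{-1}=(1-s)\gamma_0^{-1}+s\gamma_1^{-1}$. Then $|dr|=1$ for each $\gamma_s$, so $\gamma_s=dr^2+b_s$, where $b_s\geq0$ has kernel spanned by the gradient of $r$. For $\mu\in C_c^\infty(0,\infty)$ put $\gamma_{s,\mu}=dr^2+e^{2\mu(r)}b_s$. The gradient of $r$ is unchanged, and the Hessian is half the Lie derivative of the metric along the gradient. Therefore
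\[
\Hess_{\gamma_{s,\mu}}r=e^{2\mu}\big(\Hess_{\gamma_s}r+\mu'b_s\big).
\]
We have $\Hess_{\gamma_s}r\geq-Cb_s$ on the annulus, for some $C>0$. Outside it, and everywhere if $s\in\{0,1\}$, we have $\Hess_{\gamma_s}r=b_s/r$.

As $\int^\infty dr/r$ diverges, we can choose $\mu$ with $\mu'>C$ on $[1,2]$ and $\mu'>-1/r$ everywhere. Concatenate smoothly the paths $\gamma_{0,s\mu}$, $\gamma_{s,\mu}$ and $\gamma_{1,(1-s)\mu}$. Along all three, $\Hess(r^2/2)=dr^2+r\Hess r$ is positive definite away from the origin, and the metrics are Euclidean near the origin.
\end{proof}

\begin{lemma}\label{lem:nontrapping}
There is $\eta_0>0$ with the following property. If $a:\R\to[0,1]$ has compactly supported derivative, with $|a'|\leq\eta_0$ and $\int|a'|\leq2$, then every geodesic of $dt^2+g_{a(t)}$ tends to infinity in both directions.
\end{lemma}
\begin{proof}
Let $\rho=|x|^2/2$ and $u=\rho+w(t)$, and write $\dot g=\partial_sg_s$. On a vector $X+Y\partial_t$ the Hessian of $u$ equals
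\[
\Hess_{g_a}\rho\,(X,X)+\tfrac12w'a'\,\dot g(X,X)-a'Y\,\dot g(\nabla\rho,X)+w''Y^2.
\]
For constants $c_0,C>0$ depending only on the path $g_s$, this is at least
\[
\Big(\frac{c_0}2-C|w'a'|\Big)|X|^2+\Big(w''-\frac{C^2a'^2}{2c_0}\Big)Y^2.
\]
Choose $w$ with $w'(0)=0$ and $w''=C^2a'^2/c_0+e^{-t^2}$. Then $|w'|\leq2C^2\eta_0/c_0+1$, so the Hessian is positive definite when $\eta_0$ is small. Also, $u$ is proper and bounded below, and the metric is complete.

Along a geodesic ray $u$ is convex. If it were bounded above, the ray would stay in a compact set, so the second derivative of $u$ would have a positive lower bound, which is absurd. Hence $u\to\infty$ along every ray.
\end{proof}

Fix a non-decreasing function $a_0$ with $a_0=0$ for $t\ll0$, $a_0=1$ for $t\geq0$, and $a_0'\leq\eta_0$. Let $B$ be $\R^m\times\R$ with the metric $dt^2+g_{a_0(t)}$. Near infinity we use the Euclidean coordinates $(x,t)$ where $t\leq0$, and $(\varphi(x),t)$ where $t\geq0$. This makes $B$ a lens, and $\widehat B$ represents $\theta$, up to the sign convention for regluing.

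Let $B'$ be the mirror image of $B$ under $t\mapsto-t$, so that $\widehat{B'}=-\widehat B$ in $\Theta_n$. Denote the two scattering maps by $\sigma$ and $\sigma'$. The curves $x=\text{const}$ are geodesics, so
\begin{equation}\label{eq:axis}
\sigma,\sigma'\in\cG,\qquad\sigma|_{F_+}=\varphi,\qquad\sigma'|_{F_+}=\varphi^{-1}.
\end{equation}

\begin{proposition}\label{prop:cancel}
If $c(\theta,\theta)=1$, then $\sigma\sigma'$ is isotopic to the identity in $\cG$.
\end{proposition}
\begin{proof}
Let $\sigma'_L$ be the conjugate of $\sigma'$ by the translation through $Le$. This is an isotopy of $\sigma'$ in $\cG$, so it suffices to treat $\sigma\sigma_L'$ for one large $L$.

\emph{Step 1: the two lenses side by side.} Put $a_L(t)=a_0(t)a_0(L-t)$. The metric $dt^2+g_{a_L(t)}$ is Euclidean outside a compact set, so it defines a lens, with scattering map $\nu_L$. Lemma \ref{lem:nontrapping} applies to each function $sa_L$, $s\in[0,1]$, and the vertical lines are geodesics of all the corresponding metrics. Their scattering maps join the identity to $\nu_L$ in $\cG$. On the other hand, the coordinates $(\varphi(x),t)$ on the slab $0\leq t\leq L$ exhibit this lens as Euclidean space with $B$ inserted at the origin and $B'$ inserted at $Le$.

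\emph{Step 2: the order of passage.} Let $R$ be a radius for both lenses, $K=\overline D_R$ and $K'=K+Le$. An oriented line which meets $K$ and later $K'$ satisfies $|\xi-e|\leq C_1/L$. Each of $\sigma^{\pm1}$ and $(\sigma'_L)^{\pm1}$ changes $|\xi-e|$ and $|\xi+e|$ by a factor at most $C_2\geq1$. This follows from \eqref{eq:axis} and compactness of the supports. The constants are independent of large $L$, because translations preserve directions.

Suppose that $\ell$ satisfies $|\xi-e|>C_1C_2^2/L$. Then none of the lines $\ell$, $\sigma_L'\ell$, $\sigma\sigma_L'\ell$ meets $K$ and later $K'$. The geodesic with incoming line $\ell$ therefore crosses $K'$, if at all, before it crosses $K$, if at all, and its outgoing line is $\sigma\sigma_L'\ell$. Thus $\nu_L\ell=\sigma\sigma_L'\ell$. Symmetrically, $\nu_L\ell=\sigma_L'\sigma\ell$ whenever $|\xi+e|>C_1C_2^2/L$.

Set $\kappa_L=\sigma\sigma_L'\nu_L^{-1}$ and $C=C_1C_2^4$. We conclude that
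\begin{equation}\label{eq:kappa}
\kappa_L=\id\ \text{ on }\{|\xi-e|>C/L\},\qquad
\kappa_L=[\sigma,\sigma_L']\ \text{ on }\{|\xi+e|>C/L\}.
\end{equation}
In addition, $\kappa_L$ fixes every line which misses $K\cup K'$.

\emph{Step 3: rescaling.} Let $h=1/L$ and substitute $p=hP$ in the chart \eqref{eq:chart}. This multiplies the symplectic form by a constant. By Step 2, $\kappa_L$ becomes an element $\kappa^h\in\cH$, supported in a compact set independent of small $h$.

Near $F_+$, write $\sigma=(X,\Pi)$, where $X(x,0)=\varphi(x)$ and $\Pi(x,0)=0$. Its rescaling
\[
(x,P)\mapsto\big(X(x,hP),\,h^{-1}\Pi(x,hP)\big)
\]
extends smoothly to $h=0$, on every compact set. The limit is symplectic, fibrewise linear and covers $\varphi$, so it is $\hat\varphi$. Likewise, $\sigma'$ has limit $\hat\varphi^{-1}$. The translation through $Le$ acts on lines by $(x,p)\mapsto(x-Lv(p),p)$, and its rescaling is
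\[
(x,P)\mapsto\big(x-P/\sqrt{1-h^2|P|^2},\,P\big),
\]
with limit $S$. By \eqref{eq:kappa}, the path $\kappa^h$ thus extends smoothly in $\cH$ to $\kappa^0=[\hat\varphi,\check\varphi^{-1}]$.

The class of $\kappa^0$ is $c(\theta,-\theta)=c(\theta,\theta)^{-1}=1$. Hence each $\kappa^h$ is joined to the identity in $\cH$ by an isotopy supported in a compact set independent of $h$. For small $h$, the substitution $p=hP$ carries this set into $\{|p|<1\}$. Extending by the identity, we obtain an isotopy from $\kappa_L$ to the identity in $\cG$. Since $\sigma\sigma_L'=\kappa_L\nu_L$, Step 1 completes the proof.
\end{proof}

\subsection{Straightening along the axis}

The geodesic loops of Lemma \ref{lem:loops} will force us to keep the isotopy away from the directions $\pm e$. We achieve this by a Finsler modification of $B$.

\begin{proposition}\label{prop:pair}
Suppose that $c(\theta,\theta)=1$. After a compactly supported change of its Finsler Hamiltonian, $B$ is a lens whose scattering map $\tilde\sigma$ has the following property: $\tilde\sigma\sigma'$ is joined to the identity by a symplectic isotopy supported in a compact subset of $\cL\setminus(F_+\cup F_-)$.
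\end{proposition}
\begin{proof}
Let $\Gamma_s$ be an isotopy in $\cG$ with $\Gamma_0=\id$ and $\Gamma_1=\sigma\sigma'$, and let $k_s$ be the compactly supported Hamiltonian generating $\Gamma_s^{-1}$. Its vector field is tangent to the connected non-compact Lagrangians $F_\pm$, so $k_s$ vanishes on them.

Choose $t_0\geq2$ larger than the radius of $B$. Given $N\geq1$, choose a non-decreasing function $s(t)$, equal to $0$ for $t\leq t_0$ and to $1$ for $t\geq t_0e^N$, with $s'(t)\leq2/(Nt)$. Let $\chi$ be a cut-off function on $\R^m$, equal to $1$ near the origin and supported in the unit ball. In the chart \eqref{eq:chart}, put
\[
f_t(x,p)=s'(t)\,\chi(tp)\,k_{s(t)}(x,p),\qquad t\geq t_0.
\]
Its flow $\Xi_t^+$, starting from the identity at $t_0$, preserves $F_+$ and is stationary for $t\geq t_0e^N$. It agrees with $\Gamma_{s(t)}^{-1}$ on a neighbourhood of $F_+$ which is independent of $t$.

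We realise this flow by geodesics. Over the half-space $t\geq t_0$, replace the upper half of the Euclidean unit cosphere by the graph
\begin{equation}\label{eq:graph}
p_t=\sqrt{1-|p|^2}-Q(x,t,p),\qquad Q(x,t,p)=f_t\big(x-tv(p),p\big).
\end{equation}
We can write $Q=s'(t)\,t^{-1}\beta(x,tp,s(t),1/t)$, where
\[
\beta(x,P,s,h)=\chi(P)\,h^{-1}k_s\Big(x-\frac{P}{\sqrt{1-h^2|P|^2}},\,hP\Big).
\]
Since $k_s(x,0)=0$, the function $\beta$ is smooth for $h\in[0,\frac12]$. It has compact support in $(x,P)$ and does not depend on $N$. Hence $Q$ has compact support and
\[
|\partial_p^jQ|\leq Ct^{j-2}/N,\qquad j=0,1,2.
\]
For large $N$, \eqref{eq:graph} therefore defines a Finsler Hamiltonian.

On the graph \eqref{eq:graph} the coordinate $t$ increases along orbits. With $t$ as time, $(x,p)$ follows the Hamiltonian $-\sqrt{1-|p|^2}+Q$. The first term generates $(x,p)\mapsto(x+tv(p),p)$, so the line $(x-tv(p),p)$ follows the Hamiltonian $f_t$. Thus an ascending geodesic has its line changed by $\Xi^+_\infty$ and then escapes. The other geodesics in this half-space are unaffected.

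Perform the reflected construction for descending geodesics in $t\leq-t_0$, with the same function $s$, to obtain $\Xi^-_t$. Put $\Xi_t=\Xi_t^+\Xi_t^-$. A geodesic feels these changes only after it has left the slab $|t|<t_0$ for good. So $B$ is still a lens, and $\tilde\sigma=\Xi_\infty\sigma$. The isotopy $\Xi_t\Gamma_{s(t)}$ joins the identity to $\tilde\sigma\sigma'$, and it is the identity on a fixed neighbourhood of $F_+\cup F_-$.
\end{proof}

\section{Katok flows on homotopy spheres: the conjugacy theorem}\label{sec:conjugacy}

We now transplant the lenses into a Katok sphere. That metric is not flat, so we first show that a lens can be inserted in a nearly Euclidean ball with exactly prescribed effect on the flow.

\subsection{Inserting a lens}

Let $G$ be a Finsler Hamiltonian on $\overline D_{R+4}$ which is $C^\infty$-close to $|p|$. A line $\ell\in\overline\cL_{R+1}$ with direction $\xi$ enters $D_{R+3}$ transversally, at a point $x$. Let $j_G(\ell)\in S_G$ be the unique covector at $x$ which is close to $\xi$ and has the same restriction to $T_x\partial D_{R+3}$. The form $j_G^*\lambda$ depends only on this restriction, so $j_G^*d\lambda=\omega$. Thus $j_G$ identifies $\cL_{R+1}$ symplectically with a hypersurface transverse to the flow.

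\begin{lemma}\label{lem:insert}
Let $(B,H)$ be a lens of radius $R$ with scattering map $\sigma$. There are $C^\infty$-neighbourhoods $\mathcal N$ of $|p|$ on $\overline D_{R+4}$, and $\mathcal V$ of $\sigma$ among symplectomorphisms supported in $\overline\cL_R$, with the following property.

Let $(M,G)$ be a closed Finsler manifold containing $\overline D_{R+4}$ as a coordinate ball on which $G\in\mathcal N$, and let $\tau\in\mathcal V$. Replace $D_R\subset M$ by the corresponding part of $B$. The resulting manifold has a Finsler Hamiltonian $G'$, equal to $G$ outside $D_{R+3}$, such that $S_{G'}$ is equivalent to $S_G$ cut by $\tau$ along $j_G(\cL_{R+1})$. The equivalence is the identity over $M\setminus D_{R+4}$.
\end{lemma}
\begin{proof}
All limits below are in $C^\infty$, as $(G,\tau)\to(|p|,\sigma)$. Set $G_1=\chi H+(1-\chi)G$, where the function $\chi$ decreases from $1$ to $0$ across the shell $R-1<|x|<R$. Then $G_1\to H$ on the modified ball. By compactness, the $H$-geodesics in the modified ball of radius $R+3$ leave it within a uniform time, in both directions. The same is then true for $G_1$. Moreover, $|x|^2$ is strictly convex along $G$-geodesics in $D_{R+4}$, and those which meet $\overline D_R$ enter $D_{R+3}$ through $j_G(\cL_{R+1/2})$.

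Follow the $G_1$-orbit of $j_G(\ell)$ until it leaves the ball of radius $R+3$. Then follow the $G$-flow backwards to the entrance, and call the result $j_G(\sigma_1\ell)$. This defines a symplectomorphism $\sigma_1$ supported in $\overline\cL_{R+1/2}$, and $\sigma_1\to\sigma$. By \S\ref{sec:scattering}, $\sigma_1^{-1}\tau$ is the time-one map of a Hamiltonian $k_u\to0$ supported in $\overline\cL_{R+1/2}$. We may assume that $k_u=0$ for $u$ near $0$ and $1$.

Let $\Phi_G$ be the Hamiltonian flow of $G$. For $\ell\in\cL_{R+1}$, $0\leq u\leq1$ and small $|E|$, the map
\[
(\ell,u,E)\longmapsto\Phi_G^u\big(j_{G/(1+E)}(\ell)\big)
\]
gives coordinates in which $G=1+E$ and $d\lambda=\omega+dE\wedge du$. Its image consists of inward-moving covectors over $|x|>R$, where $G_1=G$. In these coordinates replace $\{E=0\}$ by $\{E=-k_u(\ell)\}$. This is a small perturbation of $S_{G_1}$, hence the cosphere bundle of a Finsler Hamiltonian $G'$. Along its orbits $\ell$ follows the flow of $k_u$. An orbit meets this region at most once while crossing the ball, by convexity of $|x|^2$. The holonomy $\sigma_1$ is therefore replaced by $\sigma_1(\sigma_1^{-1}\tau)=\tau$.

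The orbit segments which cross the ball starting from $j_G(\cL_{R+1})$ form a product $\cL_{R+1}\times[0,1]$, both in $S_{G'}$ and in the cut of $S_G$. In both cases $d\lambda$ is the pull-back of $\omega$, and corresponding segments have the same entrance and exit. For $\ell\notin\overline\cL_{R+1/2}$ the segments coincide. As no orbit is trapped, the complements of the two products coincide as well. Reparametrising the segments, slightly prolonged at both ends, gives the equivalence.
\end{proof}

\begin{remark}
The correction by $k_u$ is a version of the theorem of Burago and Ivanov that small symplectic perturbations of the lens map of a simple Finsler metric are again realised by Finsler metrics \cite{BI}. We have given a proof because our lenses need not be simple.
\end{remark}

\subsection{Cancellation along successive foci}

\begin{theorem}\label{thm:main}
Let $n\geq8$ be even and let $\theta\in\Theta_n$ satisfy $c(\theta,\theta)=1$; for instance, let $\theta=d\theta_0$ with $d^2\theta_0=0$. Let $\Sigma$ be a homotopy sphere representing $2\theta$. There is $\delta_0>0$ such that, for every $A\in\mathfrak{so}(n+1)$ with $0<\|A\|<\delta_0$, the manifold $\Sigma$ carries a Finsler metric whose geodesic flow is strictly conjugate to that of $(S^n,H_A)$.
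\end{theorem}
\begin{proof}
\emph{Step 1: choices independent of $A$.} Take the lenses $B'$ and $B$ of Proposition \ref{prop:pair}, with scattering maps $\tau_0=\sigma'$ and $\tau_1=\tilde\sigma$. Let $\Gamma_s$ be the isotopy it provides, parametrised so that $\Gamma_0=\tau_1\tau_0$ and $\Gamma_1=\id$. Choose a common radius $R$ for the lenses, and $\eta>0$, such that the isotopy is supported in a compact subset of
\[
U=\{\ell\in\cL_R:\ |\xi-e|>2\eta,\ |\xi+e|>2\eta\}.
\]
Apply Lemma \ref{lem:insert} to $B'$, to $B$, and to Euclidean space regarded as a lens of radius $R$. Let $\mathcal N$ be the intersection of the three neighbourhoods of $|p|$, and let $\mathcal V$ be the neighbourhood of the identity belonging to the Euclidean lens. Fix $J$ so large that all the maps
\[
\tau_j=\Gamma_{(j-1)/(J-1)}\,\Gamma_{(j-2)/(J-1)}^{-1},\qquad2\leq j\leq J,
\]
belong to $\mathcal V$. They are supported in $U$, and
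\begin{equation}\label{eq:product}
\tau_J\cdots\tau_2\tau_1\tau_0=\id.
\end{equation}
Shrink $\mathcal N$ so that the direction of the covector $j_G(\ell)$ is always within $\eta$ of that of $\ell$. Finally, choose $\delta_0\leq1/J$ such that $|p|+\delta\langle p,e\rangle$ lies in the interior of $\mathcal N$ for $0\leq\delta<\delta_0$.

\emph{Step 2: the metric.} Let $\delta=\|A\|\in(0,\delta_0)$, and take $o$, $e$ and $T$ as in \S\ref{sec:katok}. Identify $T_oS^n$ with $\R^n$ by an oriented isometry which matches the two vectors called $e$. The foci $T^jo$, $0\leq j\leq J$, are distinct. Indeed, if $T^jo=o$ with $1\leq j\leq J$, then every orbit starting over $o$ would return at time $j\pi<\pi/\delta$, contrary to Lemma \ref{lem:loops}. For small $\epsilon>0$ we therefore have disjoint coordinate balls
\[
\iota_j:\overline D_{R+4}\to S^n,\qquad\iota_j(x)=T^j\exp_o(\epsilon x),
\]
where $\exp$ is the round exponential map.

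As $T$ is an isometry, $G=\epsilon H_A$ has the same expression in all these charts. It converges to $|p|+\delta\langle p,e\rangle$ as $\epsilon\to0$, so it belongs to $\mathcal N$ for small $\epsilon$. Using Lemma \ref{lem:insert}, insert $B'$ in the ball $\iota_0$, $B$ in the ball $\iota_1$, and the Euclidean lens in the remaining balls, prescribing the map $\tau_j$ in the $j$th ball. Then divide the resulting Hamiltonian by $\epsilon$, and call it $H$.

Since $n$ is even, $\iota_0$ preserves orientation and $\iota_1$ reverses it. The new manifold is thus $\widehat{B'}\#(-\widehat B)$, which represents $\pm2\theta$ and is diffeomorphic to $\Sigma$.

Identify $S_G$ with $S_{H_A}$ by fibrewise dilation, and let $w:\overline\cL_{R+1}\to S_{H_A}$ be the map $j_G$ in the chart $\iota_0$. Because $\Phi^\pi$ is the lift of $T$, the corresponding map in the chart $\iota_j$ is exactly $\Phi^{j\pi}\circ w$. Hence $S_H$ is equivalent to $S_{H_A}$ cut by $\tau_j$ along
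\[
W_j=\Phi^{j\pi}\big(w(\cL_{R+1})\big),\qquad0\leq j\leq J.
\]

\emph{Step 3: returning orbits.} We claim that, for sufficiently small $\epsilon$,
\begin{equation}\label{eq:returns}
\Phi^s(w(\ell))=w(\ell')\ \text{ and }\ 0<s\leq J\pi
\quad\Longrightarrow\quad s>\pi\ \text{ and }\ \ell,\ell'\notin\overline U.
\end{equation}
The squared round distance from $o$ is strictly convex along Katok geodesics in a fixed neighbourhood of $o$. An orbit must leave this neighbourhood between two entrances into $\iota_0(D_{R+3})$, so $s$ has a positive lower bound independent of $\epsilon$. If \eqref{eq:returns} failed along a sequence $\epsilon\to0$, a subsequence of the orbits would converge to a geodesic loop at $o$ of length $s\in(0,J\pi]$. Either $s\leq\pi$, or one of its end covectors has direction at distance at least $\eta$ from both $e$ and $-e$. Since $J\pi<\pi/\delta$, this contradicts Lemma \ref{lem:loops}.

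\emph{Step 4: removing the cuts.} Fix $\epsilon$ for which \eqref{eq:returns} holds. The map $(\ell,t)\mapsto\Phi^t(w(\ell))$ then embeds $\overline\cL_{R+1}\times[0,\pi]$, and this box misses $\Phi^{j\pi}(w(\overline U))$ for $2\leq j\leq J$. By Lemma \ref{lem:slide}, the first two cuts can be replaced with a single cut by $\tau_1\tau_0$ along $W_1$.

All the remaining maps are now supported in $U$, so we may shrink each $W_j$ to $\Phi^{j\pi}(w(U))$. By \eqref{eq:returns}, the flow also embeds $\overline U\times[0,J\pi]$. Repeated use of Lemma \ref{lem:slide} leaves a single cut, by $\tau_J\cdots\tau_0$, which is trivial by \eqref{eq:product}. Thus $S_H$ is equivalent to $S_{H_A}$, and Lemma \ref{lem:moser} concludes the proof.
\end{proof}

\begin{remark}
The hypothesis $A\neq0$ is essential to the argument. The round sphere offers only two distinct foci, whereas convexity requires the correction to be divided into many small steps. In particular, we do not obtain metrics all of whose geodesics have the same prime length.
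\end{remark}

\section{Examples on exotic spheres}\label{sec:examples}

In this section we find non-trivial homotopy spheres satisfying the hypothesis of Theorem \ref{thm:main}, and then choose the wind in two ways.

\subsection{An infinite family of exotic spheres}

Let $q\geq5$ be a prime, let $t\geq2$ be an integer, and put
\begin{equation}\label{eq:dimension}
n=2(q^2-1)q^2t-2q(q-1)-2.
\end{equation}
For $q=5$ this is $n=1200t-42$. We need two results of stable homotopy theory. Miller, Ravenel and Wilson showed that the element $\beta_{tq^2/q,2}$ in the term $E_2^{2,n+2}$ of the Adams--Novikov spectral sequence at $q$ has order $q^2$ \cite[Theorem 2.6]{MRW}. This element detects a class in the stable stem $\pi_n^s$ constructed by Oka \cite{Oka1,Oka2}; see \cite[\S2]{MRW} and the summary in \cite[(1.1)--(1.2)]{ST}.

\begin{proposition}\label{prop:spheres}
For $n$ as in \eqref{eq:dimension}, there is an exotic $n$-sphere of order $q$ in $\Theta_n$ to which Theorem \ref{thm:main} applies.
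\end{proposition}
\begin{proof}
At the prime $q$, a non-zero Adams--Novikov differential raises filtration by at least $2q-1$, so none has its target in filtration two. Hence $q$ times Oka's class is non-zero in the $q$-primary part of $\pi_n^s$, and this finite group has an element of order $q^2$.

For even $n$ the image of the $J$-homomorphism has order at most two. By Kervaire and Milnor \cite{KM}, $\Theta_n$ embeds in its cokernel with index at most two. So $\Theta_n$ contains an element $\theta_0$ of order $q^2$. Take $\theta=q\theta_0$. Then $c(\theta,\theta)=1$ by Lemma \ref{lem:pairing}, and $2\theta$ has order $q$.
\end{proof}

\subsection{All geodesics closed, or only finitely many}

As usual for irreversible metrics, we count prime closed geodesics as closed orbits of the geodesic flow.

\begin{theorem}\label{thm:examples}
In every dimension $n$ of the form \eqref{eq:dimension} there is a manifold $\Sigma$, homeomorphic but not diffeomorphic to $S^n$, which carries:
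\begin{enumerate}
\item a Finsler metric all of whose geodesics are closed, and all but $n$ of which have the same prime length;
\item a Finsler metric with exactly $n$ prime closed geodesics.
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition \ref{prop:spheres} and Theorem \ref{thm:main}, it suffices to find Katok metrics with these properties and arbitrarily small non-zero wind, cf.\ \cite{Ziller}. Let $A$ have eigenvalues $0$ and $\pm ia_j$, for $1\leq j\leq n/2$. In suitable complex coordinates we have $z\cdot z=z_0^2+\sum u_jv_j$, and \eqref{eq:katok} becomes
\[
\Phi^s(z_0,u_j,v_j)=\big(e^{is}z_0,\ e^{i(1+a_j)s}u_j,\ e^{i(1-a_j)s}v_j\big).
\]
If only one coordinate is non-zero, it cannot be $z_0$. Such points form exactly $n$ closed orbits, of lengths $2\pi/(1\pm a_j)$.

For the first assertion, take $a_j=j\,n!/N$, where $N\equiv1\bmod n!$ is large. The frequencies are $(N+k\,n!)/N$, for $|k|\leq n/2$. Their numerators are pairwise coprime: a common prime factor of two of them would be at most $n$, whereas each is congruent to $1$ modulo $n!$. So every orbit with at least two non-zero coordinates is closed, with minimal period $2\pi N$.

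For the second assertion, take small $a_j$ such that $1,a_1,\dots,a_{n/2}$ are rationally independent. Any two frequencies then have irrational ratio, so no orbit with two non-zero coordinates is closed.
\end{proof}

\begin{remark}
The large dimensions come only from our way of ensuring that $c(\theta,\theta)=1$. We do not know whether the pairing $c$ is trivial. If it is, then Theorem \ref{thm:main} applies to all of $2\Theta_n$ for even $n\geq8$, including the exotic $10$-spheres of order three.
\end{remark}

\end{document}
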